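\documentclass[10pt]{amsart}
\usepackage{amssymb,enumerate,hyperref}

\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{pr}[subsubsection]{Proposition}
\newtheorem{lm}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\newtheorem{df}[subsubsection]{Definition}
\newtheorem{rem}[subsubsection]{Remark}
\newtheorem{conj}{Conjecture}
\numberwithin{equation}{section}

\DeclareMathOperator{\Shv}{Shv}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Whit}{Whit}
\DeclareMathOperator{\coeff}{coeff}
\DeclareMathOperator{\Poinc}{Poinc}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Nilp}{Nilp}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\act}{act}
\DeclareMathOperator{\prj}{pr}
\DeclareMathOperator*{\colim}{colim}
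\newcommand{\bA}{\mathbb A}
\newcommand{\bP}{\mathbb P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\cHom}{\mathcal{H}om}
\newcommand{\w}{\mathsf w}
\newcommand{\rat}{\mathrm{rat}}

\begin{document}

\title{The image of the ramified quantum Whittaker coefficient functor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the essential image of the quantum Whittaker coefficient functor for $\PGL_n$. A Whittaker sheaf comes from a connective automorphic sheaf if and only if it satisfies a linear bound on perverse degrees, a condition which is local on the curve. This gives a local description of the whole Whittaker-tempered automorphic category. It holds for every twisting, every genus and arbitrary (possibly wild) level structure, with no condition on singular support, for Betti sheaves over any field and for $\ell$-adic and mod $\ell$ sheaves in positive characteristic. The proof rests on a Lefschetz theorem for spaces of rational maps. For any reductive group, the same theorem shows that a sheaf on the space of generically trivialized bundles which satisfies an analogous bound is automorphic.
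\end{abstract}

\maketitle
\tableofcontents

\section{Introduction.}

This paper describes the essential image of the functor
$$\coeff:\Shv_\kappa(\Bun_G)\longrightarrow \Whit_\kappa(G)$$
of Whittaker coefficients of twisted automorphic sheaves, for $G=\PGL_n$ and with arbitrary ramification. Automorphy means invariance under the group of rational maps from the curve to $G$, and so appears to be a global condition. We show that it is forced by a local estimate on cohomological degrees.

\subsection{The converse problem in quantum geometric Langlands theory.}

Let $X$ be a smooth connected projective curve of genus $g$. In the Betti setting, Ben-Zvi and Nadler \cite{BZN} proposed the following deformation of the geometric Langlands correspondence.

\begin{conj}\label{conj}
There is an equivalence $\Shv_{\kappa,\Nilp}(\Bun_G)\cong\int_X\Rep_q(\check G)$.
\end{conj}

Bogdanova \cite{B2} constructs a functor from left to right. It is $\coeff$ followed by the Fundamental Local Equivalence, a local statement conjectured by Gaitsgory and Lurie. The global content of Conjecture \ref{conj}, and of its variants with ramification or without the condition on singular support, is thus a pair of statements about $\coeff$. The first is that $\coeff$ is fully faithful modulo its kernel. The second is a {\it converse theorem}, which says which Whittaker sheaves are coefficients of automorphic ones.

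\subsubsection{Earlier work.}
The kernel of $\coeff$ is studied in \cite{B1}. For untwisted unramified D-modules and the groups $\GL_n$ and $\PGL_n$, Beraldo \cite{Be} proved full faithfulness of an extended form of $\coeff$. For unramified D-modules at irrational level, full faithfulness and the de Rham quantum Langlands equivalence are proved in \cite{O} by deformation from the non-quantum equivalence.

The geometric converse problem goes back to Drinfeld \cite{Dr} and Laumon \cite{L1}, who attach a Whittaker sheaf to a local system of rank $n$ and ask whether it is automorphic. For irreducible unramified local systems this was proved by Drinfeld for $n=2$, and by Frenkel, Gaitsgory and Vilonen \cite{FGV} for all $n$, using the vanishing theorem of \cite{G1}. That theorem is about Hecke functors. For a general twisting there are too few Hecke functors even to state it.

\subsection{Main result.}\label{ss:main}
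Let $G=\PGL_n$ with $n\ge2$. Fix an effective divisor $E$ on $X$, with arbitrary multiplicities, and a smooth closed subgroup $K\subset G(\cO_E)$. Let $\Bun$ be the stack of $G$-bundles with $K$-level structure along $E$, and let $\kappa$ be any twisting on $\Bun$ (see Subsection \ref{ss:conv}).

Let $Q^d$ be Drinfeld's stack of vector bundles $\cM$ of rank $n$ and degree $d$, with a level structure on the associated $G$-bundle and non-zero sections
$$s_i\in H^0\bigl(X,\Lambda^i\cM\otimes\Omega(E)^{\binom i2}\bigr),\qquad 1\le i\le n,$$
satisfying the Pl\"ucker relations. An object $W$ of $\Whit_\kappa$ is a collection of Whittaker sheaves $W_d$ on the stacks $Q^d$, equivariant for the twists $\cM\mapsto\cM(D)$ by effective divisors. The functor $\coeff:\Shv_\kappa(\Bun)\to\Whit_\kappa$ has a left adjoint, the Poincar\'e series functor $\Poinc$. The definitions are in Section \ref{s:gen}. Put
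$$e_d=d-(n-1)(g-1),$$
and write $h(F)$ for the infimum of the integers $i$ such that $F$ lies in perverse degrees $\le i$. Call $\cF\in\Shv_\kappa(\Bun)$ {\it connective} if $h(\cF)\le0$. Call $W$ {\it connective} if
\begin{equation}\label{eq:conn}
h(W_d)\le -e_d\quad\text{for all }d.
\end{equation}

\begin{thm}\label{main}
\leavevmode
\begin{enumerate}[\rm(1)]
\item The functors $\coeff$ and $\Poinc$ preserve connective objects.
\item The unit $W\to\coeff\Poinc(W)$ is an isomorphism if $W$ is connective. More generally, it is an isomorphism if
\begin{equation}\label{eq:slope}
h(W_d)+\tfrac{n-1}{n}\,d\longrightarrow-\infty\qquad(d\to\infty).
\end{equation}
In particular, $W$ is the Whittaker coefficient of a connective automorphic sheaf if and only if $W$ is connective.
\item The functor $\coeff$ induces an equivalence from the Whittaker-tempered category $\Shv_\kappa(\Bun)/\ker(\coeff)$ onto the full subcategory of $\Whit_\kappa$ generated under shifts and colimits by the connective objects.
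\end{enumerate}
\end{thm}

Condition \eqref{eq:conn} is local on $X$ (see Corollary \ref{hasse}). It is the same for every twisting, including roots of unity of small order, and for every level structure. For the Whittaker sheaf of a local system it amounts to the perversity of Laumon's sheaf. So already in the non-quantum case, Theorem \ref{main} shows that automorphy needs neither the vanishing theorem nor irreducibility.

The mechanism behind the theorem works for all groups. Let $G$ be connected reductive, define $\Bun$ as above, and let $\Bun^{\rat}$ be the prestack of points of $\Bun$ with a trivialization at the generic point of $X$. It is a form of the unital Beilinson--Drinfeld Grassmannian. Pullback along $\Bun^{\rat}\to\Bun$ is fully faithful by the contractibility theorem of Gaitsgory \cite{G2} (see also \cite{Ba}). We describe its image.

\begin{thm}\label{main2}
Let $G$ be any connected reductive group. An object $F\in\Shv_\kappa(\Bun^{\rat})$ is the $!$-pullback of a connective sheaf on $\Bun$ if and only if
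$$h(f^!F)\le\dim\Bun-\dim T$$
for every smooth connected affine variety $T$ and every $f:T\to\Bun^{\rat}$.
\end{thm}

\begin{rem}
These results do not prove Conjecture \ref{conj}. Theorem \ref{main} is confined to type $A$. It describes all Whittaker-tempered sheaves inside the Whittaker category, and we do not compare \eqref{eq:conn} with the condition that cuts out $\int_X\Rep_q(\check G)$ in \cite{B2}. On the other hand, nothing below uses the Fundamental Local Equivalence or any case of the geometric Langlands correspondence.
\end{rem}

\subsection{Outline of the proof.}
Let $P^d$ be the stack of pairs $(\cM,s_1)$. For large $d$, the fibers of $p:P^d\to\Bun$ are projective bundles over the Jacobian, of dimension $e_d$. The iterated Fourier transform of \cite{L1} and \cite{G1} takes $W_d$ to a sheaf $F_d$ on $P^d$ without raising perverse degrees. In Section \ref{s:fourier} we adapt this construction to a twisting and a level structure. The usual next step is to show that $F_d$ descends along $p$. We replace it by two observations.

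First, fix a point $(\cM,s_1)$ of $P^d$. The fiber of $P^{d+nb}$ over the same $G$-bundle contains the symmetric power $X^{(b)}$, which parametrizes the multiples of $s_1$. This is a projective subbundle of codimension $(n-1)b+O(1)$, whereas $F_{d+nb}$ lies in degrees $\le-nb+O(1)$. By Artin's vanishing theorem, the cohomology of the fiber agrees with the cohomology with supports in $X^{(b)}$ in degrees above $-b+O(1)$. This is the Lefschetz theorem for a linear subspace, familiar from the connectedness theorems of \cite{FL}.

Second, after taking Whittaker coefficients, the cohomology with supports becomes $W_d\otimes C_*(X^{(b)})$. The Poincar\'e series is obtained by taking coinvariants for the algebra $\bigoplus_bC_*(X^{(b)})$. As in the group completion theorem, the coinvariants depend only on the limit $b\to\infty$. In the limit the error term vanishes, and the coinvariants remove the factor $C_*(X^{(b)})$.

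\subsection{Notations and conventions.}\label{ss:conv}

\subsubsection{Sheaves.}
For a scheme $Y$ of finite type, $D(Y)$ is one of the following categories.
\begin{itemize}
\item[(B)] The ground field is $\mathbb C$ and $k$ is any field. The objects are bounded complexes of sheaves of $k$-vector spaces on $Y(\mathbb C)$, constructible for some algebraic stratification. One may instead take weakly constructible complexes, with stalks of dimension at most a fixed infinite cardinal.
\item[(E)] The ground field is algebraically closed of positive characteristic different from $\ell$. The field $k$ is a finite extension of $\mathbb F_\ell$ or $\mathbb Q_\ell$ over which there is a non-trivial Artin--Schreier sheaf. The objects are bounded constructible complexes.
\end{itemize}
We let $\Shv(Y)$ be the ind-completion of $D(Y)$, and extend it to stacks and prestacks as a limit along $!$-pullbacks. Pullback and restriction always mean $!$-pullback. We use base change and the following facts (see \cite{BBD}, and \cite{MS} for the weakly constructible case).
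\begin{enumerate}[(S1)]
\item If $f$ is smooth of relative dimension $r$, then $h(f^!F)\le h(F)-r$, with equality if $f$ is surjective. If $f$ is a closed embedding given locally by $r$ equations, then $h(f^!F)\le h(F)+r$.
\item If $f$ is affine, then $h(f_*F)\le h(F)$. If $f$ is an open embedding, then $h(f_!F)\le h(F)$.
\item If $f$ is proper with fibers of dimension $\le r$, then $h(f_*F)\le h(F)+r$.
\item The condition $h(F)\le 0$ is stable under colimits. If $h(F)=-\infty$, then $F=0$.
\end{enumerate}
The last assertion holds because a scheme of finite type has finite cohomological dimension.

\subsubsection{Twistings.}
In context (B), a twisting is a $k^\times$-gerbe. In context (E), it is a gerbe for a finite abelian group of order prime to the characteristic, equipped with a character to $k^\times$. The gerbes attached to levels in \cite{B2} are examples. Every space below maps to $\Bun$, and its sheaves are twisted by the pullback of $\kappa$. We usually omit $\kappa$ from the notation. Twistings are $\bA^1$-invariant, so they are uniquely equivariant for connected unipotent groups.

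\subsubsection{Exponentials.}\label{sss:exp}
For a function $f$ on $Y$ we need a t-exact operation $F\mapsto F\otimes e^f$, additive in $f$, such that
\begin{equation}\label{eq:exp}
\prj_*(\prj^!F\otimes e^{a})=0,
\end{equation}
where $\prj:\bA^1\times Y\to Y$ is the projection and $a$ is the coordinate on $\bA^1$. Fourier inversion follows from \eqref{eq:exp} and base change. In context (E) we use the Artin--Schreier sheaf.

In context (B) we use exponential sheaves, as in \cite{KS}. That is, we replace $\Shv(Y)$ by the quotient $\Shv(Y\times\bA^1)/\Shv(Y)$ and let $e^f$ act by translation. The functor $F\mapsto\Cone(\prj^*\prj_*F\to F)$ is right t-exact and embeds the quotient in $\Shv(Y\times\bA^1)$. We define $h$ through this embedding, and (S1)--(S4) remain valid.

Let $t\in\mathbb G_m$ rescale $\bA^1$ and send $s_i$ to $t^{\binom i2}s_i$. The equivariant exponential sheaves on $\Bun$ are the ordinary sheaves, and the equivariant Whittaker sheaves form the Kirillov model of \cite{G3} and \cite{B2}. Our functors are $\mathbb G_m$-equivariant, and both connectivity and the invertibility of a map can be checked after forgetting equivariance. Theorem \ref{main} for exponential sheaves therefore implies Theorem \ref{main} for ordinary Betti sheaves and the Kirillov model.

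\section{Generalities.}\label{s:gen}

\subsection{Drinfeld's stacks.}
Put $\omega=\Omega(E)$. For $1\le m\le n$, let $Q_m=\bigsqcup_dQ_m^d$ classify vector bundles $\cM$ of rank $n$ and degree $d$, with a level structure on the associated $G$-bundle and non-zero sections $s_1,\dots,s_m$ as in Subsection \ref{ss:main}. The Pl\"ucker relations say that, at the generic point of $X$, $s_{i+1}$ is the wedge product of $s_i$ and a vector. At a field-valued point the sections define subbundles $\cM_1\subset\dots\subset\cM_m\subset\cM$. We write $Q=Q_n$ and $P=Q_1$.

For $m<n$, define $Q^+_{m+1}$ in the same way as $Q_{m+1}$, but allow $s_{m+1}$ to be zero. We have maps
$$Q_{m+1}\xrightarrow{\ j\ }Q^+_{m+1}\xrightarrow{\ \pi\ }Q_m .$$
Here $j$ is an open embedding, and $\pi$ is affine with fibers the vector spaces
\begin{equation}\label{eq:fiber}
H^0\bigl(X,\det\cM_m\otimes(\cM/\cM_m)\otimes\omega^{\binom{m+1}2}\bigr).
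\end{equation}
Let $\varpi:Q\to P$ and $p:P\to\Bun$ be the forgetful maps.

\subsection{Whittaker sheaves.}
Fix $y\in X\setminus E$, and let $Q_m^y\subset Q_m$ be the open substack on which $s_1,\dots,s_m$ do not vanish at $y$. On the formal disc at $y$ consider
$$\cV=\cO\oplus\Omega^{-1}\oplus\dots\oplus\Omega^{1-n},$$
with its standard flag $\cV_i$ and the tautological sections $v_i$ of $\cV\otimes\Omega^{i-1}$. Let $\widetilde Q^y_m\to Q_m^y$ classify identifications of $\cM$ with $\cV$ on this disc that take $s_i$ to $v_1\wedge\dots\wedge v_i$ for $i\le m$.

Let $LN_m$ be the group of upper unitriangular automorphisms $u=(u_{ij})$ of $\cV$ on the punctured disc whose off-diagonal entries lie in the first $m$ rows. It acts on $\widetilde Q_m^y$, and on $\widetilde Q_m^y\times_{Q_m}Q^+_{m+1}$, by regluing $\cM$ at $y$. On the latter space write
$$s_{m+1}=v_1\wedge\dots\wedge v_m\wedge\xi,$$
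where $\xi$ is a section of $(\cV/\cV_m)\otimes\Omega^m$. The action preserves $\xi$, and
\begin{equation}\label{eq:chi}
\chi(u)=\Res_y\Bigl(\sum_{i<m}u_{i,i+1}+\sum_{i>m}u_{mi}\xi_i\Bigr)
\end{equation}
is a character of $LN_m$ depending on $\xi$.

\begin{df}
A sheaf $F$ on $Q^+_{m+1}$ is \emph{Whittaker at $y$} if it is equivariant for $LN_m$ against $\chi$. This means the following. For every affine scheme $T$ of finite type mapping to $\widetilde Q_m^y\times_{Q_m}Q^+_{m+1}$ and every $u:\bA^r\times T\to LN_m$, the pullback of $F$ along $(a,t)\mapsto u(a,t)\cdot t$, tensored with $e^{-\chi(u)}$, is a pullback from $T$.

We let $\cC^+_{m+1}\subset\Shv(Q^+_{m+1})$ and $\cC_{m+1}\subset\Shv(Q_{m+1})$ be the full subcategories of sheaves that are Whittaker at every $y$. We put $\cC_1=\Shv(P)$.
\end{df}

The regular elements of $LN_m$ do not change the bundle, and $LN_m$ is a union of group schemes whose quotients by the regular elements are affine spaces. So this is equivariance for a union of smooth groupoids. It is preserved by colimits, and by $f^!$, $f_*$ and $f_!$ for equivariant schematic maps $f$ of finite type. The definition also applies to open substacks stable under regluing, and to products with a scheme of parameters.

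\begin{lm}\label{indep}
Over $Q_m^y\cap Q_m^{y'}$, a sheaf that is Whittaker at $y$ is Whittaker at $y'$.
\end{lm}

\begin{proof}
Take a family over a reduced affine scheme $T'$, with identifications at $y$ and $y'$, and a $T'$-point $u'$ of the group at $y'$. Let $B\subset X\times T'$ be the union of $E\times T'$ and the zeros of $s_1,\dots,s_m$. It is disjoint from $y$ and $y'$. Let $\mathfrak n$ be the coherent sheaf of endomorphisms $a$ of $\cM$ that satisfy, away from $B$,
\begin{equation}\label{eq:n}
a(\cM)\subset\cM_m,\qquad a(\cM_i)\subset\cM_{i-1}\quad(i\le m).
\end{equation}
Since $(X\setminus y)\times T'$ is affine, $\mathfrak n$ has a section $a$ with poles only at $y$ and $y'$ that vanishes to high order along $B$ and agrees with $u'-1$ to high order at $y'$.

Then $\gamma=1+a$ is an automorphism of $\cM$ away from $y$ and $y'$ that preserves all the $s_i$ and the level structure. Hence regluing by $u'$ at $y'$ and regluing by $\gamma^{-1}$ at $y$ give isomorphic families. The $1$-form in \eqref{eq:chi} attached to $\gamma$ is regular away from $y$ and $y'$. By the residue theorem, $\chi_{y'}(u')=\chi_y(\gamma^{-1})$. Now take $T'=\bA^r\times T$.
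\end{proof}

\subsection{Whittaker coefficients and Poincar\'e series.}\label{ss:div}
The commutative monoid $\Div=\bigsqcup_{b\ge0}X^{(b)}$ acts on $Q_m$ over $\Bun$ by
$$\act:Q_m^d\times X^{(b)}\to Q_m^{d+nb},\qquad(\cM,s_i,D)\mapsto(\cM(D),s_i).$$
This map is proper. Indeed, its source is the closed substack of $Q_m^{d+nb}\times X^{(b)}$ on which each $s_i$ vanishes along $iD$. The preimage of $Q_m^y$ is the locus in $Q_m^y\times X^{(b)}$ where $y\notin D$, and there $\act$ commutes with regluing. So $\act^!$ and $\act_!$ preserve Whittaker sheaves.

For a scheme $S$, let $\cC(S)\subset\Shv(Q\times S)$ be the category of Whittaker sheaves. We define
\begin{equation}\label{eq:whit}
\Whit_\kappa=\Tot\,\cC(\Div^\bullet),
\end{equation}
the limit along $!$-pullbacks over the bar construction $Q\times\Div^\bullet$ of the action. An object is a sheaf $W=(W_d)\in\cC_n$ with a coherent system of isomorphisms $\act^!W_{d+nb}\cong\prj^!W_d$.

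\begin{rem}
Rational sections $s_i$ become regular after a twist by a large divisor. So the points of $Q/\Div$ are the points of $\Bun$ with a generic reduction to the maximal unipotent subgroup, twisted by $\check\rho(\Omega)$. Thus \eqref{eq:whit} is a unital form of the global Whittaker category of \cite{G3} and \cite[Section 2.1]{B2}.
\end{rem}

Let $\w$ be the right adjoint of $\varpi_!:\cC(S)\to\Shv(P\times S)$. It is $\varpi^!$ followed by Whittaker $*$-averaging. Passing to right adjoints in $\varpi_!\act_!=\act_!\varpi_!$, and in the same identity for the other maps of the bar construction, we see that $\w$ commutes with the pullbacks in \eqref{eq:whit}. Hence $\w\circ p^!$ lifts to a functor
$$\coeff:\Shv_\kappa(\Bun)\to\Whit_\kappa .$$
We denote its left adjoint by $\Poinc$. A formula for it is given in \eqref{eq:bar}.

\section{Fourier expansion with level structure.}\label{s:fourier}

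This section proves the following statement. Without twisting and level structure it is due to Gaitsgory \cite{G1}, and we follow his method.

\subsection{The statement.}

\begin{pr}\label{unfold}
For every scheme $S$ of finite type:
\begin{enumerate}[\rm(a)]
\item the functor $\varpi_!:\cC(S)\to\Shv(P\times S)$ is fully faithful, and $h(\varpi_!W)\le h(W)$;
\item its right adjoint $\w$ preserves colimits;
\item for every quasi-compact open $U\subset Q\times S$ there is a quasi-compact open $U'\subset P\times S$ such that $h(\w F|_U)\le h(F|_{U'})$ for all $F$.
\end{enumerate}
\end{pr}

The scheme $S$ plays no role in the proof, and we omit it.

\subsection{Actions of a vector group.}
Let a vector space $V$ of dimension $r$ act on a stack $Z$ by $\alpha:V\times Z\to Z$. Let $\mathcal D\subset\Shv(Z\times V^*)$ consist of the sheaves that are $V$-equivariant against $\langle\xi,v\rangle$, where $\xi\in V^*$. Let $\pi:Z\times V^*\to Z$ be the projection.

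\begin{lm}\label{ft}
The functor $\pi_!:\mathcal D\to\Shv(Z)$ is an equivalence. Neither it nor its inverse increases $h$.
\end{lm}

\begin{proof}
The right adjoint of $\pi_!$ is $\pi^!$ followed by $*$-averaging:
\begin{equation}\label{eq:Phi}
\Phi(F)=\prj_*\bigl(\tilde\alpha^!F\otimes e^{-\langle\xi,v\rangle}\bigr)[-2r].
\end{equation}
Here $\tilde\alpha:V\times Z\times V^*\to Z$ is induced by $\alpha$, and $\prj$ forgets $V$. Up to a shift, $\Phi$ is $\alpha^!$ followed by Fourier transform along $V$. The functor $\alpha^!$ is an equivalence onto the sheaves equivariant for the action $(v,z)\mapsto(v-v',v'z)$, and Fourier transform identifies these with $\mathcal D$. So $\Phi$ is an equivalence.

By \eqref{eq:exp} and base change, $\pi_*\Phi(F)$ is the restriction of $\alpha^!F$ to $v=0$, which is $F$. Hence $\pi_!\cong\pi_*$ on $\mathcal D$, and this functor does not increase $h$ by (S2). The map $\tilde\alpha$ is smooth of relative dimension $2r$ and $\prj$ is affine, so $\Phi$ does not increase $h$ either.
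\end{proof}

\subsection{One step of the expansion.}

\begin{lm}\label{step}
The functor $\pi_!:\cC^+_{m+1}\to\cC_m$ is an equivalence and does not increase $h$. Its inverse is given locally by \eqref{eq:Phi}.
\end{lm}

\begin{proof}
Fix $y\notin E$, a uniformizer $z$ at $y$ and an integer $\nu>0$. On the formal disc put $R=\cHom(\cV/\cV_m,\Omega^{1-m})$, which we regard as the $m$-th row of $LN_m$. Put
$$V=z^{-\nu}R/R,\qquad H_\nu=LN_{m-1}\cdot z^{-\nu}R\subset LN_m .$$
The residue pairing identifies $V^*$ with the space of sections $\xi$ of $(\cV/\cV_m)\otimes\Omega^m$ modulo $z^\nu$. The restriction of \eqref{eq:chi} to $H_\nu$ depends only on the class of $\xi$ in $V^*$.

Regard $V^*$ as a vector bundle over $Q^y_m$. Taking the jet of $\xi$ gives a fiberwise linear map $\iota:Q^+_{m+1}\to V^*$ over $Q_m^y$. Let $Q_m^{y,\nu}$ be the open substack over which $\iota$ is injective. There $\iota$ is finite and a universal homeomorphism onto its image. Regluing does not change $\det\cM_m$ or $\cM/\cM_m$, so by \eqref{eq:fiber} it preserves $Q_m^{y,\nu}$. These open substacks cover $Q_m$. By Zariski descent and Lemma \ref{indep}, it suffices to work over an open substack of $Q_m^{y,\nu}$ stable under regluing, and to impose the Whittaker conditions at $y$ only.

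\smallskip
{\it Step 1.} Let $\mathcal D_\nu$ be the category of sheaves on $V^*$ equivariant for $H_\nu$ against $\chi$. We claim that $!$-pushforward is an equivalence $\mathcal D_\nu\to\cC_m$.

Let $\mathsf U$ be the space of polar parts of order $\le\nu$ of sections of $\cHom(\cV/\cV_m,\cV_m)$. Let $\mathsf U'\subset\mathsf U$ consist of those with values in $\cV_{m-1}$, so that $\mathsf U/\mathsf U'=V$. Regluing by $\mathsf U$ does not change $\cM_m$ or $\cM/\cM_m$ near $y$. After we trivialize these two bundles modulo $z^\nu$, the vector group $\mathsf U$ therefore acts on our stack. All constructions are equivariant for changes of these trivializations.

The character $\chi$ vanishes on $\mathsf U'$. So the objects of $\cC_m$ and of $\mathcal D_\nu$ descend to the quotient $Z$ by $\mathsf U'$ and to $Z\times V^*$ respectively. Apply Lemma \ref{ft} to the action of $V$ on $Z$. The subgroup $LN_{m-1}$ is normal in $H_\nu$, and its character $\chi$ is invariant under conjugation and independent of $\xi$. Hence both pushforward and averaging over $V$ preserve equivariance for $LN_{m-1}$. This proves the claim.

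\smallskip
{\it Step 2.} We claim that every $F\in\mathcal D_\nu$ is supported on the image of $\iota$.

Take a point $(\cM,s_1,\dots,s_m,\xi)$ of $V^*$ over any field, and put $\cL_i=\cM_i/\cM_{i-1}$. Let $\mathfrak n$ be the bundle of endomorphisms satisfying \eqref{eq:n}. Let $a\in H^0(X\setminus y,\mathfrak n(-E))$ be such that $1+a\in H_\nu$. Regluing by $1+a$ does not change our point. Suppose that $\chi(1+a)=0$ for all such $a$. The surjection
$$\mathfrak n\to\bigoplus_{i<m}\cHom(\cL_{i+1},\cL_i)\ \oplus\ \cHom(\cM/\cM_m,\cL_m),$$
twisted by $\cO(-E)$, is surjective on sections over the affine curve $X\setminus y$. So we may test $\chi$ on each summand separately.

Let $\sigma_i=s_i/s_{i-1}$, with $s_0=1$. It is a rational section of $\cL_i\otimes\omega^{i-1}$. By the residue theorem, the vanishing of $\chi$ on the $i$-th summand forces the rational map
$$\sigma_{i+1}/\sigma_i:\cL_i\to\cL_{i+1}\otimes\omega$$
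to be regular. Since $\sigma_1$ is regular, so are $\sigma_2,\dots,\sigma_m$. By Serre duality, the vanishing of $\chi$ on the last summand means that $\xi$ is the jet of $\tau(\sigma_m)$ for a regular map $\tau:\cL_m\to(\cM/\cM_m)\otimes\omega$. Then $s_{m+1}=s_m\wedge\tau(\sigma_m)$ is an element of \eqref{eq:fiber} with jet $\xi$. So our point lies in the image of $\iota$.

Now let $T$ be an integral affine scheme mapping to the complement of that image. Apply the above at the generic point of $T$. After shrinking $T$ we obtain a section $a$ for which $c=\chi(1+a)$ is invertible. The family $1+ta$, $t\in\bA^1$, acts trivially and has character $tc$. So $\prj^!(F|_T)\otimes e^{-tc}$ is a pullback from $T$. Its pushforward to $T$ vanishes by \eqref{eq:exp}, and hence $F|_T=0$. The claim follows by noetherian induction.

\smallskip
{\it Step 3.} By Steps 1 and 2, $\pi_!$ is an equivalence from the $(H_\nu,\chi)$-equivariant sheaves on $Q_{m+1}^+$ to $\cC_m$. Over the same open substack this holds for every $\nu'\ge\nu$. The source categories are nested full subcategories, so they coincide. Since $LN_m=\bigcup_{\nu'}H_{\nu'}$, they equal $\cC^+_{m+1}$. The remaining assertions are those of Lemma \ref{ft}.
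\end{proof}

\begin{proof}[Proof of Proposition \ref{unfold}]
The functor $\varpi_!$ is the composition of the functors $\pi_!j_!:\cC_{m+1}\to\cC_m$. Each is fully faithful and does not increase $h$, by Lemma \ref{step} and (S2). This proves (a).

The right adjoint of $\pi_!j_!$ is given locally by $j^!\Phi$, so it preserves colimits and does not increase $h$. By \eqref{eq:Phi}, its value over a quasi-compact open substack of $Q_m^{y,\nu}$ depends only on the restriction to the $\mathsf U$-saturation of that substack, which is quasi-compact. This proves (b) and (c).
\end{proof}

\section{A Lefschetz theorem for rational sections.}\label{s:lef}

In this section $B$ is any algebraic stack locally of finite type, with a twisting and a map to $\Bun_{\PGL_n}$. We let
$$p:P=\bigsqcup_dP^d\to B$$
classify a lift of the $\PGL_n$-bundle to a vector bundle $\cM$ of degree $d$, together with a non-zero section $s$ of $\cM$. The monoid $\Div$ acts on $P$ over $B$. For $B=\Bun$ this is the stack $P$ considered above.

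\subsection{The fibers of \texorpdfstring{$p$}{p}.}

\begin{lm}\label{fibers}
The map $p:P^d\to B$ is proper, and $h(p^!\cF|_{P^d})\le h(\cF)-e_d$. Over a quasi-compact open substack of $B$, it is smooth of relative dimension $e_d$ for $d\gg0$.
\end{lm}

\begin{proof}
Locally in the smooth topology, we may assume that $B$ is affine and choose a lift $\cM_0$. Then $P^d$ classifies a line bundle $\cL$ of fixed degree and a non-zero section of $\cM_0\otimes\cL$, up to isomorphism.

Choose an effective divisor $D_0$ such that $H^1(X,\cM_0\otimes\cL(D_0))$ always vanishes. The non-zero sections of $\cM_0\otimes\cL(D_0)$ give a projective bundle over the product of $B$ with a component of the Picard variety. Its relative dimension over $B$ is
$$d+n\deg D_0+n(1-g)-1+g=e_d+n\deg D_0 .$$
Inside it, $P^d$ is cut out locally by $n\deg D_0$ equations. Now apply (S1). For $d\gg0$ we may take $D_0=0$.
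\end{proof}

\subsection{The estimate.}
The two maps $\prj,\act:P^d\times X^{(b)}\to P$ are proper and agree after composition with $p$. For $F\in\Shv(P^{d+nb})$, the counit $p_!\prj_!\act^!F=p_!\act_!\act^!F\to p_!F$ gives by adjunction a map
\begin{equation}\label{eq:lambda}
\lambda_b(F):\prj_*\act^!F\longrightarrow p^!p_!F
\end{equation}
of sheaves on $P^d$.

\begin{pr}\label{lef}
For every quasi-compact open $U'\subset P^d$ there is a constant $c$ such that
$$h\bigl(\Cone\lambda_b(F)|_{U'}\bigr)\le h(F)+(n-1)b+c$$
for all $b\gg0$ and all $F\in\Shv(P^{d+nb})$.
\end{pr}

\begin{proof}
Choose a smooth cover $T\to U'$ by an affine scheme of finite type such that $T\to B$ lifts to an affine smooth chart of $B$. Then $T\to B$ is a closed embedding, given by $c_1$ equations say, followed by a smooth map. By (S1), pullback along any base change of $T\to B$ raises $h$ by at most $c_1$. So the pullback $F_Z$ of $F$ to
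$$Z=T\times_BP^{d+nb}$$
satisfies $h(F_Z)\le h(F)+c_1$.

Let $(\cM,s)$ be the universal pair over $T$. Let $J$ be the Picard variety in degree $b$, with a chosen Poincar\'e bundle. For $b\gg0$ the groups $H^1(X,\cL)$ and $H^1(X,\cM_t\otimes\cL)$ vanish for all $t\in T$ and $\cL\in J$. Multiplication by $s$ then gives an exact sequence of vector bundles on $T\times J$,
$$0\to\cE'\to\cE\to\cE''\to0,$$
where $\cE'$ and $\cE$ have fibers $H^0(X,\cL)$ and $H^0(X,\cM_t\otimes\cL)$. By Riemann--Roch, $\cE''$ has rank
$$r=d+(n-1)(b+1-g).$$

We have $Z=\bP(\cE)$ and $T\times X^{(b)}=\bP(\cE')$, and the map $(\prj,\act):T\times X^{(b)}\to Z$ is the linear embedding $i$. By proper base change, the pullback of \eqref{eq:lambda} to $T$ is the pushforward of $i_*i^!F_Z\to F_Z$ along $Z\to T$. Its cone is therefore the $*$-pushforward of the restriction of $F_Z$ along
$$\bP(\cE)\setminus\bP(\cE')\longrightarrow\bP(\cE'')\longrightarrow T .$$
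The first map is an affine bundle. The second is proper of relative dimension $r-1+g$. By (S2) and (S3), the cone has $h\le h(F)+c_1+r-1+g$. This proves the proposition, since $r-(n-1)b$ does not depend on $b$.
\end{proof}

\section{The converse theorem.}\label{s:proof}

\subsection{Poincar\'e series as coinvariants.}
Let
$$A=C_*(\Div)=\bigoplus_{b\ge0}C_*(X^{(b)})$$
be the complex of chains on $\Div$. It is a connective commutative algebra, augmented by $C_*(\Div)\to C_*(\mathrm{pt})=k$. Let $x\in H_0(X)\subset H_0(A)$ be the class of a point. For an $A$-module $\mathsf M$ in a cocomplete DG category, put
$$\mathsf M[x^{-1}]=\colim(\mathsf M\xrightarrow{x}\mathsf M\xrightarrow{x}\cdots).$$
Since $A$ is commutative and the augmentation sends $x$ to $1$, we have
\begin{equation}\label{eq:loc}
\mathsf M\otimes_Ak\cong\mathsf M[x^{-1}]\otimes_Ak .
\end{equation}

Let $W\in\Whit_\kappa$, and put
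$$F_d=\varpi_!W_d,\qquad\cG_d=p_!F_d,\qquad\cG=\bigoplus_d\cG_d .$$
The $\Div$-equivariant structure of $W$ makes $\cG$ an $A$-module. The action maps are
\begin{equation}\label{eq:action}
\cG_d\otimes C_*(X^{(b)})=p_!\varpi_!\prj_!\prj^!W_d\cong p_!\varpi_!\act_!\act^!W_{d+nb}\longrightarrow\cG_{d+nb}.
\end{equation}

Mapping spaces in a limit of categories are limits of mapping spaces. So $\Poinc(W)$ is the geometric realization of the $!$-pushforwards to $\Bun$ of the restrictions of $W$ to $Q\times\Div^\bullet$. The term in simplicial degree $i$ is $\cG\otimes A^{\otimes i}$, and the simplicial object is the bar construction. Thus
\begin{equation}\label{eq:bar}
\Poinc(W)\cong\cG\otimes_Ak .
\end{equation}

\subsection{Proof of Theorem \ref{main}.}

\begin{proof}[Proof of {\rm(1)}]
The functor $\coeff$ preserves connective objects by Lemma \ref{fibers} and Proposition \ref{unfold}(c).

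Let $W$ be connective. Then $h(F_d)\le-e_d$ by Proposition \ref{unfold}(a). On any quasi-compact open substack of $\Bun$, Lemma \ref{fibers} and (S3) give $h(\cG_d)\le0$ for $d\gg0$. The element $x$ maps $\cG_d$ to $\cG_{d+n}$, so $\cG[x^{-1}]$ is connective. Since $A$ is connective, \eqref{eq:loc} and \eqref{eq:bar} show that $\Poinc(W)$ is connective.
\end{proof}

\begin{proof}[Proof of {\rm(2)}]
Assume \eqref{eq:slope}, and fix $d$. It suffices to prove that the unit is an isomorphism on $Q^d$. The stacks $P^d$ and $P^{d'}$ lie over different components of $\Bun_{\PGL_n}$ unless $d'\equiv d\pmod n$. So we have an $A$-module
$$\mathsf M:=(\w p^!\cG)|_{Q^d}=\bigoplus_{b\in\mathbb Z}\mathsf M_b,\qquad\mathsf M_b=(\w p^!\cG_{d+nb})|_{Q^d}.$$
By Proposition \ref{unfold}(b) and \eqref{eq:bar}, the restriction of $\coeff\Poinc(W)$ to $Q^d$ is $\mathsf M\otimes_Ak$.

The unit of the adjunction $(p_!\varpi_!,\w p^!)$ is a map $W_d\to\mathsf M_0$. It extends to a map of $A$-modules
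$$\mu:W_d\otimes A\to\mathsf M,$$
and the unit of $(\Poinc,\coeff)$ on $Q^d$ is $\mu\otimes_Ak$. By \eqref{eq:loc}, it is enough to prove that $\Cone(\mu)[x^{-1}]=0$.

Consider the component $\mu_b:W_d\otimes C_*(X^{(b)})\to\mathsf M_b$ for $b\ge0$. The functor $\w$ commutes with $\act^!$ by Subsection \ref{ss:div}. It also commutes with $\prj_*$, because $\varpi_!$ commutes with $\prj^*$. Moreover, $\w F_{d+nb}\cong W_{d+nb}$ by Proposition \ref{unfold}(a). Hence
$$\w\prj_*\act^!F_{d+nb}\cong\prj_*\act^!W_{d+nb}\cong W_d\otimes C_*(X^{(b)}).$$
Under this isomorphism
$$\mu_b=\w\bigl(\lambda_b(F_{d+nb})\bigr),$$
since both maps are adjoint to \eqref{eq:action}.

Let $U\subset Q^d$ be a quasi-compact open substack. Propositions \ref{unfold} and \ref{lef} give a constant $c$ such that, for $b\gg0$,
$$h\bigl(\Cone(\mu_b)|_U\bigr)\le h(F_{d+nb})+(n-1)b+c\le h(W_{d+nb})+(n-1)b+c .$$
By \eqref{eq:slope}, the right-hand side tends to $-\infty$. By (S4), the colimit of the objects $\Cone(\mu_b)$ along multiplication by $x$ vanishes on $U$, and hence on $Q^d$. The object $\Cone(\mu)[x^{-1}]$ is a direct sum of copies of this colimit, so it is zero.

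A connective $W$ satisfies \eqref{eq:slope}. The last assertion of (2) then follows from (1).
\end{proof}

\begin{proof}[Proof of {\rm(3)}]
Let $\mathcal W\subset\Whit_\kappa$ be the subcategory generated by the connective objects. Every sheaf on $\Bun$ is the colimit of its perverse truncations, which are bounded above, and $\coeff$ preserves colimits. So $\coeff$ takes values in $\mathcal W$ by (1). By (2), the unit is an isomorphism on all of $\mathcal W$. Thus $\coeff:\Shv_\kappa(\Bun)\to\mathcal W$ has a fully faithful left adjoint, and therefore identifies $\mathcal W$ with the quotient by its kernel.
\end{proof}

\begin{rem}\label{axioms}
This section uses only the following facts about $\varpi:Q\to P$ and the categories $\cC(S)$. The map $\varpi$ is $\Div$-equivariant. The categories are preserved by colimits, and by $f^!$ and $f_!$ for the maps $f$ of the bar construction. Finally, Proposition \ref{unfold} holds. So the conclusions of Theorem \ref{main} are valid for any such data over any base $B$ as in Section \ref{s:lef}. In particular they hold when $Q$ is a $\Div$-stable open substack of $P$ and $\cC(S)=\Shv(Q\times S)$.
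\end{rem}

\section{Applications.}

\subsection{Automorphy is local on the curve.}
For an open subset $U\subset X$, let $Q_U\subset Q$ be the open substack on which all zeros of $s_n$ lie in $U$.

\begin{cor}\label{hasse}
Let $\{U_i\}$ be open subsets of $X$ such that every finite subset of $X$ is contained in one of them, and let $W\in\Whit_\kappa$. Suppose that for each $i$ there is a connective $\cF_i\in\Shv_\kappa(\Bun)$ with $W|_{Q_{U_i}}\cong\coeff(\cF_i)|_{Q_{U_i}}$. Then $W\cong\coeff(\cF)$ for a connective $\cF$.
\end{cor}

No compatibility between the sheaves $\cF_i$ is required.

\begin{proof}
The open substacks $Q_{U_i}$ cover $Q$. So $W$ is connective by Theorem \ref{main}(1), and Theorem \ref{main}(2) applies.
\end{proof}

\subsection{Lifting of automorphy.}
We work in context (E). Let $\Lambda$ be the ring of integers in a finite extension $L$ of $\mathbb Q_\ell$, with residue field $\mathbb F$. Let $W$ be a $\Div$-equivariant Whittaker sheaf whose components $W_d$ are constructible complexes of $\Lambda$-modules.

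\begin{cor}
If $W\otimes^L_\Lambda\mathbb F$ is the Whittaker coefficient of a connective automorphic sheaf, then so is $W\otimes_\Lambda L$.
\end{cor}

\begin{proof}
By Nakayama's lemma applied to stalks, $h(W_d\otimes L)\le h(W_d\otimes^L\mathbb F)$. Now use Theorem \ref{main}.
\end{proof}

If the twisting has order a power of $\ell$, it is trivial over $\mathbb F$. In that case the corollary deduces metaplectic automorphy from untwisted automorphy.

\subsection{Arbitrary reductive groups.}
For a variety $Y$, let $Y^{\rat}$ be the prestack of rational maps from $X$ to $Y$. An $S$-point is a map to $Y$ from an open subset of $X\times S$ that surjects onto $S$, taken up to shrinking that subset. The prestack $\Bun^{\rat}$ is defined in the same way, using trivializations over such open subsets.

\begin{pr}\label{open}
Let $U\subset\bP^{n-1}$ be a non-empty open subset, and let $T$ be a smooth affine variety with a twisting. The pullback $\Shv(T)\to\Shv(T\times U^{\rat})$ is fully faithful. Its image contains every $F$ for which $h(f^!F)+\dim S$ is bounded above as $f:S\to T\times U^{\rat}$ ranges over all maps from smooth connected affine varieties.
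\end{pr}

\begin{proof}
In Section \ref{s:lef}, take $B=T$ with the trivial $\PGL_n$-bundle. Then $P$ is the product of $T$ with the space of quasi-maps from $X$ to $\bP^{n-1}$. Let $Q\subset P$ be the open subset on which the generic point of $X$ maps to $U$. It is stable under $\Div$, and there is a $\Div$-invariant map $\rho:Q\to T\times U^{\rat}$. Consider the pullbacks
$$\Shv(T)\longrightarrow\Shv(T\times U^{\rat})\xrightarrow{\ \rho^!\ }\Tot\,\Shv(Q\times\Div^\bullet).$$

We first show that $\rho^!$ is fully faithful. For a quasi-map, agreeing generically with a given rational map is a closed condition. So each $Q^d\to T\times U^{\rat}$ is proper, and the left adjoint of $\rho^!$ commutes with base change to a scheme $S$. After stratifying $S$, we may assume that its family of rational maps extends to a map $X\times S\to\bP^{n-1}$. The base change of $Q$ is then $S\times\Div$, up to nilpotents. The counit becomes the map $F\otimes A\otimes_Ak\to F$, which is an isomorphism.

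The composite of the two pullbacks is the functor $\coeff$ of Remark \ref{axioms}. It is conservative, because $Q\to T$ has a section given by a constant map. By Theorem \ref{main}(3) it is therefore fully faithful. This proves the first assertion.

Let $F$ satisfy the stated bound. For $d\gg0$ the scheme $Q^d$ is smooth of dimension $\dim T+e_d$, or empty. So $\rho^!F$ satisfies \eqref{eq:slope}, and by Theorem \ref{main}(2) it is a pullback from $T$. Since $\rho^!$ is fully faithful, so is $F$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
The stack $\Bun$ is smooth. Locally, a map to it from a smooth variety $T$ is a closed embedding of smooth varieties followed by a smooth map. So by (S1) the pullback of a connective sheaf satisfies the stated bound.

Conversely, suppose that $F$ satisfies the bound. We may assume that $G$ is non-trivial. By \cite{DS}, a family of $G$-bundles on $X$ admits a Borel reduction \'etale locally on the base, and so it admits a generic trivialization \'etale locally on the base. Hence $\Bun$ has a smooth cover by affine varieties $T$ such that
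$$T\times_{\Bun}\Bun^{\rat}\cong T\times G^{\rat}.$$

Cover $G$ by finitely many translates $U_i$ of the big Bruhat cell. Every intersection $U_I=\bigcap_{i\in I}U_i$, for $I$ non-empty, is isomorphic to a non-empty open subset of $\bP^{\dim G}$. The prestacks $U_i^{\rat}$ form an open cover of $G^{\rat}$, with intersections $U_I^{\rat}$. By Proposition \ref{open}, each pullback $\Shv(T)\to\Shv(T\times U_I^{\rat})$ is fully faithful and contains the restriction of $F$ in its image. Take the limit over the poset of non-empty sets $I$, which is contractible. We find that $\Shv(T)\to\Shv(T\times G^{\rat})$ is fully faithful and contains the restriction of $F$ in its image.

The same holds for every affine variety smooth over such a $T$. By smooth descent, $F$ is the pullback of some $\cF\in\Shv_\kappa(\Bun)$. Finally, each of our charts $T\to\Bun$ lifts to $\Bun^{\rat}$. So $h(\cF|_T)\le\dim\Bun-\dim T$, and $\cF$ is connective by (S1).
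\end{proof}

\begin{thebibliography}{BZN}

\bibitem[Ba]{Ba} J.~Barlev, \emph{D-modules on spaces of rational maps}, Compos. Math. 150 (2014).

\bibitem[BBD]{BBD} A.~Beilinson, J.~Bernstein, P.~Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).

\bibitem[BZN]{BZN} D.~Ben-Zvi, D.~Nadler, \emph{Betti geometric Langlands}, in: Algebraic geometry: Salt Lake City 2015, Proc. Sympos. Pure Math. 97.2, 2018.

\bibitem[Be]{Be} D.~Beraldo, \emph{On the extended Whittaker category}, Selecta Math. 25 (2019).

\bibitem[B1]{B1} E.~Bogdanova, \emph{Non-vanishing of quantum geometric Whittaker coefficients}, arXiv:2508.19058.

\bibitem[B2]{B2} E.~Bogdanova, \emph{Quantum Betti geometric Langlands functor}, arXiv:2606.29585.

\bibitem[Dr]{Dr} V.~Drinfeld, \emph{Two-dimensional $\ell$-adic representations of the fundamental group of a curve over a finite field and automorphic forms on $\GL(2)$}, Amer. J. Math. 105 (1983).

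\bibitem[DS]{DS} V.~Drinfeld, C.~Simpson, \emph{$B$-structures on $G$-bundles and local triviality}, Math. Res. Lett. 2 (1995).

\bibitem[FGV]{FGV} E.~Frenkel, D.~Gaitsgory, K.~Vilonen, \emph{On the geometric Langlands conjecture}, J. Amer. Math. Soc. 15 (2002).

\bibitem[FL]{FL} W.~Fulton, R.~Lazarsfeld, \emph{Connectivity and its applications in algebraic geometry}, in: Lecture Notes in Math. 862, Springer, 1981.

\bibitem[G1]{G1} D.~Gaitsgory, \emph{On a vanishing conjecture appearing in the geometric Langlands correspondence}, Ann. of Math. 160 (2004).

\bibitem[G2]{G2} D.~Gaitsgory, \emph{Contractibility of the space of rational maps}, Invent. Math. 191 (2013).

\bibitem[G3]{G3} D.~Gaitsgory, \emph{The local and global versions of the Whittaker category}, Pure Appl. Math. Q. 16 (2020).

\bibitem[KS]{KS} M.~Kontsevich, Y.~Soibelman, \emph{Cohomological Hall algebra, exponential Hodge structures and motivic Donaldson--Thomas invariants}, Commun. Number Theory Phys. 5 (2011).

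\bibitem[L]{L1} G.~Laumon, \emph{Correspondance de Langlands g\'eom\'etrique pour les corps de fonctions}, Duke Math. J. 54 (1987).

\bibitem[MS]{MS} L.~Maxim, J.~Sch\"urmann, \emph{Constructible sheaf complexes in complex geometry and applications}, in: Handbook of Geometry and Topology of Singularities III, Springer, 2022.

\bibitem[O]{O} OpenAI, \emph{Global quantum geometric Langlands at irrational level}, preprint, October 2026, \url{https://github.com/openai/math}.

\end{thebibliography}

\end{document}
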